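\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,parskip,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\M{\mathsf{M}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\N{\mathbb{N}}
\def\E{\mathbb{E}}
\def\cA{\mathcal{A}}
\def\cR{\mathcal{R}}
\def\fa{\mathfrak{a}}
\def\ba{\mathbf{a}}
\def\Rp{\operatorname{Re}}
\def\gd{\operatorname{grad}}
\def\dv{\operatorname{div}}

\begin{document}

\title[The angle of the functional calculus]{The angle of the functional calculus for diffusion semigroups and for elliptic systems on arbitrary manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be either a coercive second order system in divergence form, with bounded measurable coefficients, on an arbitrary Riemannian manifold, or the negative generator of a semigroup that is contractive on $L_1$ and $L_\infty$. Throughout the open range of $p$ in which $A$ is sectorial on $L_p$, we prove that it has a bounded $H^\infty$-calculus whose angle is at most the larger of its sectoriality angles on $L_p$ and $L_2$. No completeness, curvature bound, volume doubling or kernel estimate is assumed. For self-adjoint $A$, and so for every symmetric contraction semigroup, the angle of the calculus equals the angle of sectoriality, and bounds for compactly supported spectral multipliers imply H\"ormander's theorem with the same smoothness threshold. We also construct a non-symmetric positive contraction semigroup for which the two angles differ. This settles the question whether they always coincide on $L_p$.
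\end{abstract}
\maketitle

\section{\bf Introduction}

This article is concerned with the regularity theory of parabolic equations on spaces whose singularities are subject to no restriction. Its starting point is the work of Y.~Shao \cite{Sha16} on operators
\begin{equation}\label{1.1}
\cA u=-\dv(\vec a\cdot\gd u)+\nabla_{a_1}u+a_0u
\end{equation}
on the singular manifolds of H.~Amann \cite{Ama13}. There $\cA$ is realized through a coercive form, and analytic semigroups are obtained on weighted $L_p$-spaces, for $1<p<\infty$ if $u$ is scalar and for $p=2$ if $u$ is a tensor field.

Nonlinear problems call for more than generation, namely for maximal regularity or, better, a bounded $H^\infty$-calculus. Two numbers are attached to the realization $A_p$ of an operator $A$ on $L_p$: the angle of sectoriality $\omega(A_p)$, and the angle $\omega_\infty(A_p)$ of the $H^\infty$-calculus, which we set equal to $\infty$ if there is no such calculus. Generation of a bounded analytic semigroup means $\omega(A_p)<\pi/2$, while maximal regularity follows from $\omega_\infty(A_p)<\pi/2$. For abstract operators, generation does not imply maximal regularity \cite{KalLan00}, even if it holds for all $1<p<\infty$ at once \cite{Fac14}.

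There are three main ways to estimate $\omega_\infty$. Parametrix constructions need a model for the singularity, such as a cone \cite{SchSei18}. Singular integral methods need kernel or off-diagonal estimates and control of the volume growth \cite{Aus07,BluKun03,DuoRob96}. Methods based on contractivity need no geometry. They go back to E.M.~Stein \cite{Ste70}, M.~Cowling \cite{Cow83} and D.~Lamberton \cite{Lam87}; see \cite{EGH26} for recent quantitative results. The best angle in this direction is due to A.~Carbonaro and O.~Dragi\v cevi\'c \cite{CarDra17}, who proved by a Bellman function argument that
\begin{equation}\label{1.2}
\omega_\infty(A_p)\le \arcsin|1-2/p|
\end{equation}
for all symmetric contraction semigroups. They also treated non-symmetric Ornstein--Uhlenbeck operators \cite{CarDra19} and scalar $p$-elliptic operators on arbitrary open sets \cite{CarDra20}. The bound \eqref{1.2} is optimal for the class as a whole, but it does not give the angle of an individual operator. Moreover, semigroups generated by systems are usually not contractive on $L_p$.

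We consider two classes of operators. The first consists of the negative generators of all semigroups that are contractive on $L_1$ and $L_\infty$. The second consists of all coercive systems in divergence form with bounded measurable coefficients, on any Riemannian manifold. For both classes we prove
\begin{equation}\label{1.3}
\omega(A_p)\le\omega_\infty(A_p)\le\max\{\omega(A_p),\omega(A_2)\}
\end{equation}
for every $p$ in the interior of the range where $A$ is sectorial. For self-adjoint $A$ this becomes
\begin{equation}\label{1.4}
\omega_\infty(A_p)=\omega(A_p).
\end{equation}
In particular, \eqref{1.4} holds for $1<p<\infty$ for every symmetric contraction semigroup, and for the Laplacian on tensor fields of every Riemannian manifold. It contains \eqref{1.2}, because the corresponding bound for $\omega(A_p)$ is known \cite{Kri11,LisPer95}. For systems, \eqref{1.3} shows that mere boundedness of the semigroup on one space $L_r$ gives maximal regularity on every $L_p$ with $p$ strictly between $2$ and $r$.

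When $\omega(A_p)=0$, one can ask for multipliers of finite smoothness. We show, for the self-adjoint operators in both classes, that uniform bounds for $F(tA)$ with $F$ supported in a fixed interval imply the full H\"ormander multiplier theorem, with an arbitrarily small loss of derivatives. This principle is due to A.~Carbery \cite{Car86} and A.~Seeger \cite{See88} for Fourier multipliers, and was extended in \cite{SYY14} to operators with generalized Gaussian estimates on doubling spaces. The abstract theorems of \cite{KriWei18} assume $R$-bounds in place of norm bounds.

It is an old question, going back to \cite{CDMY96}, whether \eqref{1.4} holds for every operator with a bounded $H^\infty$-calculus. N.J.~Kalton \cite{Kal03} gave a counterexample on a uniformly convex space, and there is one on a closed subspace of $L_p$ \cite{KLW23}. As far as we know, the case of $L_p$ itself has remained open. It is raised, in terms of the $R$-sectorial angle, in \cite[Problem~1]{Fac15}, which also asks about positive contraction semigroups. We show that the answer is negative for every $p\neq2$, even for such semigroups. The same example shows that $\omega(A_2)$ cannot be removed from \eqref{1.3}.

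The proof of \eqref{1.3} rests on one observation. For $p>2$, a square function estimate amounts to a bound for $\sum_k\int|T_kf_k|^2w$, where $w\ge0$ is an arbitrary weight in $L_q$, $q=(p/2)'$, and $T_k$ acts at the time scale $2^k$. Let $\chi_k$ be the \emph{square root} of the average of $w$ at that scale. By convexity, the oscillations of the $\chi_k$ are summable in $\ell_{2q}(L_{2q})$. If we commute $\chi_k$ with $T_k$, the main term needs only the $L_2$-norm of $T_k$, and the commutators can be summed by H\"older's inequality using only norm bounds. The model for this splitting is the inequality of H.P.~Rosenthal \cite{Ros70} and D.L.~Burkholder \cite{Bur73} for martingales.

The article has the following structure. Section~2 introduces the two classes and recalls the results we quote. Section~3 contains a commutator estimate, and Section~4 the square function inequality just described. The main results, Theorems~\ref{main}, \ref{hormander} and \ref{counter}, are stated and proved in Section~5. In Section~6 we apply them to the Laplacian and to \eqref{1.1}. We make no assertion at the endpoints of the range of sectoriality, and we do not describe the domain of $A_p$.

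\textbf{Assumptions on manifolds:}
$(\M,g)$ is a smooth, second countable Riemannian manifold, from which all boundary and singular points have been deleted. It carries a measure $\mu$ with a smooth positive density, and a Hermitian vector bundle $V$ of finite rank with a metric connection $\nabla$. Nothing else is assumed.

\textbf{Notations:}
$(X,\mu)$ is a $\sigma$-finite standard Borel measure space. $L_r$ denotes the Lebesgue space of complex functions on $X$, or of sections of $V$ if $X=\M$. We write $\|\cdot\|_r$ for its norm and for the operator norm on it, and $\langle\cdot,\cdot\rangle$ for the $L_2$-pairing. We put $\Sigma_\theta=\{z\ne0:|\arg z|<\theta\}$. Constants $C$ may change from line to line.

\section{\bf Preliminaries}

\subsection{\bf Sectorial operators}
Let $1<p<\infty$. A closed, densely defined operator $A$ on $L_p$ is \emph{sectorial} if, for some $\theta\in(0,\pi)$, the operators $z(z-A)^{-1}$ exist and are uniformly bounded for $z\notin\overline{\Sigma_\theta}$. The infimum of these $\theta$ is $\omega(A)$. Injectivity is not required. Let $H_0^\infty(\Sigma_\theta)$ consist of the holomorphic functions with $|\varphi(z)|\le C\min\{|z|,|z|^{-1}\}^\varepsilon$ for some $\varepsilon>0$. For $\theta>\omega(A)$ the Dunford integral defines $\varphi(A)$, and $\omega_\infty(A)$ is the infimum of those $\theta\in(\omega(A),\pi)$ for which $\|\varphi(A)\|_p\le C\|\varphi\|_\infty$ on $H_0^\infty(\Sigma_\theta)$.

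For a sequence $(T_k)_{k\in\Z}$ of operators, $\cR_p(T_k)$ denotes the norm of $(f_k)\mapsto(T_kf_k)$ on $L_p(\ell_2)$. It is invariant under shifts of the index and obeys the Riesz--Thorin theorem. Moreover, $\cR_{p'}(T_k^*)=\cR_p(T_k)$ and $\cR_2(T_k)=\sup_k\|T_k\|_2$.

\begin{prop}\label{known}
Suppose that $\omega_\infty(A)<\infty$.
\begin{itemize}
\item[(a)] If $\varphi$ is rational, has all its poles in $(-\infty,0)$, and vanishes at $0$ and $\infty$, then $\|(\varphi(2^kA)f)_k\|_{L_p(\ell_2)}\le C\|f\|_p$.
\item[(b)] $A$ is $R$-sectorial of angle $\omega_\infty(A)$. In particular, $\cR_p(z(z-2^kA)^{-1})<\infty$ if $|\arg z|>\omega_\infty(A)$.
\item[(c)] If $\omega_\infty(A)<\pi/2$, then $A$ has maximal regularity: for $1<s<\infty$, the solution of $u'+Au=f$, $u(0)=0$, satisfies
$$\|u'\|_{L_s(\R_+,L_p)}+\|Au\|_{L_s(\R_+,L_p)}\le C\|f\|_{L_s(\R_+,L_p)}.$$
\end{itemize}
\end{prop}
\begin{proof}
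For (a), apply the calculus to finite sums $\sum\pm\varphi(2^kz)$ and use Khintchine's inequality. For (b) and (c), see \cite[Section~5]{KalWei01} and \cite{DorVen87}. The kernel of $A$ splits off, since $L_p$ is reflexive.
\end{proof}

\subsection{\bf Two classes of operators}

\begin{definition}
$A$ is a \emph{diffusion operator} if $-A$ generates a strongly continuous semigroup on $L_2(X,\mu)$ which is contractive in the norms of $L_1$ and $L_\infty$.
\end{definition}
Neither positivity nor symmetry is assumed. The self-adjoint case is that of symmetric contraction semigroups.

Let $\kappa\ge0$ be a locally bounded measurable function on $\M$. Put
$$Du=(\nabla u,\kappa u),\qquad W=\{u\in W^1_{2,\rm loc}(\M,V):u,Du\in L_2\}.$$
Let $\mathscr F$ be a family of closed subsets of $\M$ which contains the compact sets and is stable under finite unions. We denote by $W_0$ the closure in $W$ of the sections supported in some member of $\mathscr F$. The compact sets give the Dirichlet condition, all closed sets give the Neumann condition, and other families give mixed conditions.

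\begin{definition}
$A$ is an \emph{elliptic system} if it is the operator in $L_2$ associated with a form
$$\fa(u,v)=\int_\M(\ba Du|Dv)\,d\mu,\qquad u,v\in W_0,$$
where $\ba$ is a measurable field of endomorphisms of $(T^*\M\otimes V)\oplus V$ and, for some $\Lambda\ge1$,
\begin{equation}\label{coercive}
|\ba|\le\Lambda\ \text{ a.e.},\qquad \Rp\fa(u,u)\ge\Lambda^{-1}\|Du\|_2^2,\quad u\in W_0.
\end{equation}
\end{definition}
A degenerate or singular scalar factor in the principal part is absorbed by the choice of $g$, and singular lower order terms by the choice of $\kappa$; see Section~6.2. If $A$ is an elliptic system, then so is $A+\omega$ for $\omega\ge0$, with $(\kappa^2+\omega)^{1/2}$ in place of $\kappa$. Both classes are stable under taking adjoints.

For $A$ in either class, let $I(A)$ be the interior of the interval
$$\{r\in(1,\infty):\ \sup_{t>0}\|(1+tA)^{-1}\|_r<\infty\}.$$
Thus $I(A)=(1,\infty)$ for a diffusion operator. Let $p\in I(A)$. As $t\to0$, we have $(1+tA)^{-1}\to1$ strongly in $L_2$, and hence, by interpolation, in $L_p$. So these operators are the resolvents of a sectorial operator $A_p$ on $L_p$, and $(A_p)^*=(A^*)_{p'}$. We often omit the index $p$, and we write
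$$J_k=(1+2^kA)^{-1},\qquad k\in\Z.$$
In both classes $\|J_k\|_2\le1$.

\begin{prop}\label{known2}
Let $A$ be a diffusion operator.
\begin{itemize}
\item[(a)] There is a strongly continuous semigroup of positive operators $P_t$, contractive on $L_1$ and $L_\infty$, with $|e^{-tA}f|\le P_t|f|$.
\item[(b)] $\omega_\infty(A_p)\le\pi/2$ for $1<p<\infty$.
\end{itemize}
\end{prop}
\begin{proof}
For (a), take the modulus semigroup of Kipnis and Kubokawa \cite[Section~7.2]{Kre85}. Part (b) is the transference theorem for subpositive contraction semigroups \cite{CoiWei76,Cow83,Fen97}; see also \cite[Section~2]{Fac15}.
\end{proof}

\subsection{\bf Averaging operators}
We attach to $A$ a sequence of operators $R_k$ on scalar functions. For a diffusion operator, $R_k$ is the adjoint of $\int_0^\infty e^{-s}P_{2^ks}\,ds$, so that
\begin{equation}\label{dom}
|J_kf|\le R_k^*|f|.
\end{equation}
For an elliptic system, $R_k=(1+2^kL)^{-1}$, where $L$ is the self-adjoint operator of the Dirichlet form $\|dv\|_2^2$ on $H^1=\{v\in W^1_{2,\rm loc}(\M):v,dv\in L_2\}$. No domination holds in this case.

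In both cases the $R_k$ are positive, commute, and are contractive on every $L_r$. The resolvent identity gives
\begin{equation}\label{resid}
(1-R_k)R_j=2^{k-j}R_k(1-R_j),\qquad R_k=\tfrac12(1+R_k)R_{k-1}.
\end{equation}
The $R_k$ are Abel means of a semigroup, so the Hopf--Dunford--Schwartz maximal theorem \cite{Kre85} yields
\begin{equation}\label{maximal}
\|\sup_kR_k|w|\|_q\le C\|w\|_q,\qquad1<q<\infty.
\end{equation}
Since $X$ is standard, there is a positive measure $\nu_k$ on $X\times X$ with
$$\iint\eta(x)\chi(y)\,d\nu_k=\int\eta\,R_k\chi\,d\mu .$$
We adjoin to $X$ a point $\dagger$, at which all functions are set equal to zero, and add to $\nu_k$ the measures $(1-R_k1)\mu$ on $X\times\{\dagger\}$ and $(1-R_k^*1)\mu$ on $\{\dagger\}\times X$. Then both marginals of $\nu_k$ agree with $\mu$ on $X$. For an elliptic system, $\nu_k$ is symmetric. Writing $\delta\chi(x,y)=\chi(x)-\chi(y)$, we have for real $\chi$
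\begin{equation}\label{delta}
\|\chi-R_k\chi\|_r\le\|\delta\chi\|_{L_r(\nu_k)},\qquad
\|\delta\chi\|_{L_2(\nu_k)}^2=2\langle\chi-R_k\chi,\chi\rangle .
\end{equation}
The first relation follows by duality, and the second by expanding the square.

\section{\bf Commutator estimates}

\subsection{\bf Elliptic systems near $L_2$}
In this subsection $A$ is an elliptic system. We have
\begin{equation}\label{energy}
\|D(1+tA)^{-1}f\|_2\le Ct^{-1/2}\|f\|_2,\qquad\|u-(1+tA)^{-1}u\|_2\le Ct^{1/2}\|Du\|_2
\end{equation}
for $f\in L_2$ and $u\in W_0$. The first bound is immediate from \eqref{coercive}. The second follows from the first for $A^*$, since $\langle u-(1+tA)^{-1}u,h\rangle=t\fa(u,(1+tA^*)^{-1}h)$. We shall also use Kato's inequality: if $u\in W$, then $|u|\in H^1$ and $|d|u||\le|\nabla u|$.

Given $r\in(1,\infty)$, $u\in W_0$ and $0<n_1<n_2<\infty$, put
\begin{equation}\label{phi}
\varphi=\big(\max\{n_1,\min\{|u|,n_2\}\}\big)^{\varepsilon},\qquad\varepsilon=r/2-1.
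\end{equation}
The maps $u\mapsto\varphi u$ and $u\mapsto\varphi^2u$ preserve supports, are continuous in $L_2$, and send bounded sets of $W$ to bounded sets. Since $W_0$ is weakly closed, they leave $W_0$ invariant.

\begin{lem}\label{test}
Suppose that, for some $c\ge0$ and all $u,n_1,n_2$,
\begin{equation}\label{diss}
\Rp\fa(u,\varphi^2u)\ge c\|\varphi\,d|u|\|_2^2 .
\end{equation}
If $f\in L_2\cap L_r$ and $u=(1+tA)^{-1}f$, then
\begin{equation}\label{meyers}
\|u\|_r^r+ct\int_{\{u\ne0\}}|u|^{r-2}\big|d|u|\big|^2\,d\mu\le\|f\|_r^r .
\end{equation}
Condition \eqref{diss} holds with $c=1/(2\Lambda)$ for $r=r_0:=2+1/(3\Lambda^2)$. In particular, $2\in I(A)$.
\end{lem}
\begin{proof}
Testing the equation with $\varphi^2u$ gives
$$\|\varphi u\|_2^2+ct\|\varphi\,d|u|\|_2^2\le\int|f||u|\varphi^2\,d\mu.$$
Let $n_1\to0$ if $\varepsilon\ge0$, and $n_2\to\infty$ if $\varepsilon<0$. Then $\varphi$ is still bounded and $\varphi\le|u|^\varepsilon$, whence $(|u|\varphi^2)^{r'}\le|u|^2\varphi^2$. So the right side is at most $\|f\|_r\|\varphi u\|_2^{2/r'}$. It follows that $\|\varphi u\|_2^2\le\|f\|_r^r$, and then that the right side is at most $\|f\|_r^r$. Removing the other truncation gives \eqref{meyers}.

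Now let $r=r_0$, so that $\varepsilon=1/(6\Lambda^2)$. Put $v=\varphi u$ and $\xi=(d\varphi\otimes u,0)$. Then
$$|\xi|\le\varepsilon\varphi\big|d|u|\big|\le\varepsilon\big|d|v|\big|\le\varepsilon|Dv|,\qquad
\fa(u,\varphi^2u)=\int\big(\ba(Dv-\xi)\,\big|\,Dv+\xi\big)\,d\mu .$$
Hence $\Rp\fa(u,\varphi^2u)\ge(\Lambda^{-1}-3\varepsilon\Lambda)\|Dv\|_2^2$, which implies \eqref{diss}. The same argument applies to $A^*$, so $(r_0',r_0)\subset I(A)$.
\end{proof}

\begin{lem}\label{smooth}
Let $2<p\in I(A)$. There is $\gamma>0$ such that
$$\big\|\delta|J_kf|\big\|_{L_p(\nu_j)}\le C2^{-\gamma(k-j)}\|f\|_p,\qquad j\le k.$$
\end{lem}
\begin{proof}
We use nonlinear interpolation as in \cite{Tar72}. Put $\Psi(f)=\delta|J_kf|$ and $\sigma=2^{(j-k)/2}$, and choose $r\in I(A)$ with $r>p$. Let $f=f_0+f_1$ with $f_0\in L_2$ and $f_1\in L_r$. By \eqref{delta}, the inequality $1-R_j\le2^jL$, Kato's inequality and \eqref{energy},
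$$\|\Psi(f_0)\|_{L_2(\nu_j)}^2\le2^{j+1}\|DJ_kf_0\|_2^2\le C\sigma^2\|f_0\|_2^2 .$$
Also $\|\Psi(f)-\Psi(f_0)\|_{L_r(\nu_j)}\le2\|J_kf_1\|_r\le C\|f_1\|_r$. The $K$-functionals of the couples $(L_2,L_r)$ therefore satisfy $K(s,\Psi(f))\le C\sigma K(s/\sigma,f)$. Now $L_p=(L_2,L_r)_{\theta,p}$ for some $\theta\in(0,1)$, with constants independent of the measure. Thus $\|\Psi(f)\|_{L_p(\nu_j)}\le C\sigma^{1-\theta}\|f\|_p$.
\end{proof}

\subsection{\bf Commutators with averaged functions}
From here to the end of Section~4, $A$ belongs to either class and
$$2<p\in I(A),\qquad \frac1p+\frac1{2q}=\frac12,\quad\text{that is,}\quad q=(p/2)'.$$
Constants depend only on $A$ and $p$. If $S$ acts on both $L_2$ and $L_p$, and $\chi\in L_{2q}$ is a real function, then $[\chi,S]f=\chi Sf-S(\chi f)$ maps $L_p$ into $L_2$. We denote the norm of this map by $\|[\chi,S]\|$. Clearly
\begin{equation}\label{trivial}
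\|[\chi,S]\|\le(\|S\|_2+\|S\|_p)\|\chi\|_{2q}.
\end{equation}

\begin{lem}\label{restricted}
There is $\gamma_0>0$ with the following property. Suppose that $f$, $h$ and a real function $\eta$ are bounded by $1$, and that each vanishes outside a set of measure at most $m$. Then
$$|\langle[R_j\eta,J_k]f,h\rangle|\le C2^{-\gamma_0(j-k)}m,\qquad j\ge k.$$
\end{lem}
\begin{proof}
Put $\chi=R_j\eta$, $s=2^j$ and $t=2^k$.

(i) Let $A$ be a diffusion operator. For a simple function $\tilde\chi=\sum b_i1_{U_i}$, where the $U_i$ form a partition of $X$, we have
$$\langle[\tilde\chi,J_k]f,h\rangle=\sum_{i,l}(b_l-b_i)\langle J_k(1_{U_i}f),1_{U_l}h\rangle .$$
Using \eqref{dom} and approximating $\chi$ in $L_2$, we get
$$|\langle[\chi,J_k]f,h\rangle|\le\iint|\delta\chi|\,|f(x)|\,|h(y)|\,d\nu_k\le m^{1/2}\|\delta\chi\|_{L_2(\nu_k)}.$$
By \eqref{resid} and \eqref{delta}, $\|\delta\chi\|_{L_2(\nu_k)}^2\le4(t/s)m$. This proves the assertion.

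(ii) Let $A$ be an elliptic system. Then $|\chi|\le1$, $|L\chi|\le2/s$ and $\|d\chi\|_2^2\le m/s$. For bounded real $v\in H^1$,
\begin{align*}
\|v\,d\chi\|_2^2&=\int\chi v^2L\chi\,d\mu-2\int\chi v\,(d\chi|dv)\,d\mu\\
&\le\tfrac2s\|v\|_2^2+\tfrac12\|v\,d\chi\|_2^2+2\|dv\|_2^2 .
\end{align*}
By truncation we obtain, for all real $v\in H^1$,
\begin{equation}\label{hardy}
\|v\,d\chi\|_2^2\le\tfrac4s\|v\|_2^2+4\|dv\|_2^2 .
\end{equation}
In particular, multiplication by $\chi$ is bounded on $W$, and so preserves $W_0$.

Put $u=J_kf$ and $u^*=J_k^*h$. For $\ell>0$ we have $|u|\le\ell+v$, where $v=(|u|-\ell)^+$. By \eqref{meyers},
$$\|v\|_2^2+t\|dv\|_2^2\le C\ell^{2-r_0}m .$$
Using \eqref{hardy} and choosing $\ell=(s/t)^{1/r_0}$, we find
$$t\big\||u|\,d\chi\big\|_2^2\le C\big(\ell^2t/s+\ell^{2-r_0}\big)m\le C(t/s)^{1-2/r_0}m .$$
The same bound holds for $u^*$. Testing the equation for $u^*$ with $\chi u$, and that for $u$ with $\chi u^*$, gives
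$$\langle[\chi,J_k]f,h\rangle=t\fa(\chi u,u^*)-t\fa(u,\chi u^*).$$
The terms in which $\chi$ is not differentiated cancel. By \eqref{energy}, the modulus of the rest is at most
$$\Lambda t\big(\||u|\,d\chi\|_2\|Du^*\|_2+\|Du\|_2\||u^*|\,d\chi\|_2\big)\le C(t/s)^{1/2-1/r_0}m .$$
This completes the proof.
\end{proof}

A multilinear Marcinkiewicz argument turns this into a strong estimate.

\begin{prop}\label{comm}
There is $\gamma>0$ such that, for all real $\eta\in L_{2q}$ and $j\ge k$,
$$\|[R_j\eta,J_k]\|\le C2^{-\gamma(j-k)}\|\eta\|_{2q}.$$
\end{prop}
\begin{proof}
Put $\Theta(f,h,\eta)=\langle[R_j\eta,J_k]f,h\rangle$ and $(p_1,p_2,p_3)=(p,2,2q)$. The open interval $I(A)$ contains $2$ and $p$. So there is $\varepsilon>0$ such that, by H\"older's inequality,
\begin{equation}\label{open}
|\Theta(f,h,\eta)|\le C\|f\|_{r_1}\|h\|_{r_2}\|\eta\|_{r_3}
\end{equation}
whenever $\sum_i1/r_i=1$ and $|1/r_i-1/p_i|\le\varepsilon$.

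Call a function or section an $(r,n)$-atom if it is bounded by $2^{-n/r}$ and vanishes outside a set of measure at most $2^n$. Suppose that the three arguments of $\Theta$ are $(p_i,n_i)$-atoms, and put $n=\max n_i-\min n_i$. Increase $1/p_i$ by $\varepsilon$ for the smallest $n_i$, and decrease it by $\varepsilon$ for the largest. Then \eqref{open} gives $|\Theta|\le C2^{-\varepsilon n}$. Lemma~\ref{restricted} gives $|\Theta|\le C2^{n-\gamma_0(j-k)}$. A weighted geometric mean of these bounds is
\begin{equation}\label{atoms}
|\Theta|\le C2^{-\varepsilon n/2}2^{-\gamma(j-k)},\qquad\gamma=\frac{\varepsilon\gamma_0}{2+2\varepsilon}.
\end{equation}
Let $f\in L_r$, and let $f^*$ be the decreasing rearrangement of $|f|$. The part of $f$ on $\{f^*(2^n)<|f|\le f^*(2^{n-1})\}$ is an $(r,n)$-atom multiplied by $\alpha_n=2^{n/r}f^*(2^{n-1})$, and $\sum_{n\in\Z}\alpha_n^r\le4\|f\|_r^r$. Expand all three arguments in this way and insert \eqref{atoms}. For fixed differences $n_2-n_1$ and $n_3-n_1$, sum over $n_1$ by H\"older's inequality. The factor $2^{-\varepsilon n/2}$ then makes the sum over the differences converge.
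\end{proof}

\section{\bf A square function inequality}

\subsection{\bf Square roots of averaged weights}
Fix $w\ge0$ with $\|w\|_q=1$, and put
$$w_k=R_kw,\qquad\chi_k=w_k^{1/2}.$$
Note that $\|\chi_k\|_{2q}\le1$. No constant below depends on $w$.

\begin{lem}\label{entropy}
There is a sequence with $\|(c_k)\|_{\ell_{2q}}\le C$ such that each of
$$\|\chi_k-\chi_{k-1}\|_{2q},\quad\|\delta\chi_k\|_{L_{2q}(\nu_k)},\quad\|\delta\chi_{k-1}\|_{L_{2q}(\nu_k)},\quad\|\chi_k-R_k\chi_k\|_{2q}$$
is at most $c_k$.
\end{lem}
\begin{proof}
For $a,b\ge0$ put $\mathsf B(a,b)=a^q-b^q-qb^{q-1}(a-b)$. Then
\begin{equation}\label{bregman}
|a^{1/2}-b^{1/2}|^{2q}\le C\,\mathsf B(a,b).
\end{equation}
Indeed, both sides are homogeneous of degree $q$. On the segment $a+b=1$, the function $\mathsf B$ is positive except for a zero of order two at $a=b$, where the left side vanishes to order $2q>2$.

By \eqref{resid}, $w_{k-1}+R_kw_{k-1}=2w_k$. So the terms linear in $a-b$ cancel in the following sum:
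$$\int\mathsf B(w_{k-1},w_k)\,d\mu+\iint\mathsf B\big(w_{k-1}(y),w_k(x)\big)\,d\nu_k=2\|w_{k-1}\|_q^q-2\|w_k\|_q^q .$$
The right sides add up to at most $2$. By \eqref{bregman}, the numbers
$$c_k=\|\chi_k-\chi_{k-1}\|_{2q}+\|\chi_k(x)-\chi_{k-1}(y)\|_{L_{2q}(\nu_k)}$$
therefore satisfy $\sum c_k^{2q}\le C$. They bound the first three quantities by the triangle inequality, and the fourth by \eqref{delta}.
\end{proof}

\begin{definition}
A sequence $(S_k)_{k\in\Z}$ of operators acting on $L_2$ and $L_p$ is of \emph{type $(N,K)$} if $\|S_k\|_2,\|S_k\|_p\le N$ and
$$\|[\chi,S_k]\|\le K\|[\chi,J_k]\|\quad\text{for all real }\chi\in L_{2q}\text{ and all }k.$$
\end{definition}

\begin{lem}\label{low}
If $(S_k)$ is of type $(N,K)$, then the $\ell_{2q}$-norm of the sequence $(\|[\chi_k,S_k]\|)_k$ is at most $CN\log(2+K/N)$.
\end{lem}
\begin{proof}
Put $\eta_j=\chi_j-\frac12(1+R_{j+1})\chi_{j+1}$. Then $\|\eta_j\|_{2q}\le2c_{j+1}$, and \eqref{resid} gives $R_j\eta_j=R_j\chi_j-R_{j+1}\chi_{j+1}$. Hence, for $n>k$,
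$$\chi_k=(\chi_k-R_k\chi_k)+\sum_{j=k}^{n-1}R_j\eta_j+R_n\chi_n .$$
By Proposition~\ref{comm}, $\|[R_n\chi_n,S_k]\|\to0$ as $n\to\infty$. The same proposition and \eqref{trivial} now yield
$$\|[\chi_k,S_k]\|\le2Nc_k+C\sum_{j\ge k}\min\{N,K2^{-\gamma(j-k)}\}\,c_{j+1}.$$
The assertion follows from Young's inequality for sequences.
\end{proof}

\begin{lem}\label{high}
There is a sequence with $\|(e_k)\|_{\ell_{2q}}\le C$ such that
$$\|w^{1/2}J_kf\|_2\le\|\chi_kf\|_2+e_k\|f\|_p,\qquad f\in L_p,\quad k\in\Z.$$
\end{lem}
\begin{proof}
For a diffusion operator, \eqref{dom} and Jensen's inequality give $|J_kf|^2\le R_k^*(|f|^2)$. So we may take $e_k=0$.

Let $A$ be an elliptic system. Put $v=|J_kf|$ and $m_j=\|\chi_jv\|_2$. By \eqref{resid} and the symmetry of $\nu_j$,
$$m_{j-1}^2-m_j^2=\frac12\int v^2(1-R_j)w_{j-1}\,d\mu=\frac14\iint\delta(v^2)\,\delta(\chi_{j-1}^2)\,d\nu_j .$$
The last integrand is the product of $\delta v$, $\delta\chi_{j-1}$ and
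$$\big(v(x)+v(y)\big)\big(\chi_{j-1}(x)+\chi_{j-1}(y)\big).$$
Since $R_jw_{j-1}\le2w_j$, the third factor has norm at most $2m_{j-1}+2\sqrt2\,m_j$ in $L_2(\nu_j)$. H\"older's inequality with exponents $p,2q,2$, together with Lemmas~\ref{smooth} and \ref{entropy}, therefore gives
$$|m_{j-1}-m_j|\le c_j\|\delta v\|_{L_p(\nu_j)}\le C2^{-\gamma(k-j)}c_j\|f\|_p,\qquad j\le k.$$
As $j\to-\infty$, we have $w_j\to w$ in $L_q$, and so $m_j\to\|w^{1/2}J_kf\|_2$. On the other hand,
$$m_k\le\|\chi_kf\|_2+\|[\chi_k,J_k]\|\,\|f\|_p .$$
Thus we may take $e_k=\|[\chi_k,J_k]\|+C\sum_{j\le k}2^{-\gamma(k-j)}c_j$. This sequence is bounded in $\ell_{2q}$ by Lemma~\ref{low}, applied with $S_k=J_k$, and by Young's inequality.
\end{proof}

\subsection{\bf From norm bounds to square function bounds}

\begin{theorem}\label{square}
If $(S_k)$ is of type $(N,K)$, then
$$\cR_p(J_kS_k)\le CN\log(2+K/N).$$
\end{theorem}
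\begin{proof}
Let $\|(f_k)\|_{L_p(\ell_2)}=1$. Since $p>2$, we have $\sum_k\|f_k\|_p^p\le1$. Apply Lemma~\ref{high} to $S_kf_k$ and commute $\chi_k$ with $S_k$. This gives
$$\|w^{1/2}J_kS_kf_k\|_2\le N\|\chi_kf_k\|_2+\big(\|[\chi_k,S_k]\|+Ne_k\big)\|f_k\|_p .$$
We take $\ell_2$-norms. By \eqref{maximal},
$$\sum_k\|\chi_kf_k\|_2^2\le\int\big(\sup_kR_kw\big)\sum_k|f_k|^2\,d\mu\le C .$$
The remaining term is the product of a sequence in $\ell_{2q}$ and one in $\ell_p$. By Lemmas~\ref{low} and \ref{high}, its $\ell_2$-norm is at most $CN\log(2+K/N)$. Hence
$$\int w\sum_k|J_kS_kf_k|^2\,d\mu\le CN^2\log^2(2+K/N).$$
It remains to take the supremum over $w$.
\end{proof}

\section{\bf The functional calculus on $L_p$}

\subsection{\bf Resolvents and Littlewood--Paley estimates}
In this subsection $A$ belongs to either class, and $p$ is any point of $I(A)$.

\begin{prop}\label{resolvent}
If $\max\{\omega(A_p),\omega(A_2)\}<\theta\le\pi$, then
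$$\sup_{|\arg z|=\theta}\cR_p\big(z(z-2^kA)^{-1}\big)<\infty .$$
\end{prop}
\begin{proof}
The case $p=2$ is trivial, and by duality we may assume $p>2$. Shifting the index, we may assume $1\le|z|\le2$. We have $z(z-2^kA)^{-1}=J_kS_k$, where
$$S_k=-z+(1+z)z(z-2^kA)^{-1}=z\big((1+z)J_k-1\big)^{-1}.$$
By the first expression, the $S_k$ are uniformly bounded on $L_2$ and $L_p$. By the second,
$$[\chi,S_k]=-\frac{1+z}{z}\,S_k[\chi,J_k]S_k ,$$
where the left factor $S_k$ acts on $L_2$ and the right one on $L_p$. So $(S_k)$ is of type $(C,C)$, and Theorem~\ref{square} applies.
\end{proof}

Put $\psi(z)=z(1+z)^{-2}$ and $\Phi(z)=(1+5z+10z^2)(1+z)^{-5}$. Then $\Phi(z)=1+O(z^3)$ at $0$ and $\Phi(z)=O(z^{-3})$ at $\infty$. Hence
$$\Phi(z)-\Phi(2z)=\psi(z)^2\tilde\psi(z)$$
with a rational function $\tilde\psi$ as in Proposition~\ref{known}(a). By telescoping,
\begin{equation}\label{partition}
\sum_{k\in\Z}(\psi^2\tilde\psi)(2^kz)=1,
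\end{equation}
and the partial sums are uniformly bounded on every $\Sigma_\theta$ with $\theta<\pi$.

\begin{lem}\label{bochner}
Let $B$ be the elliptic system with $\ba={\rm id}$. Then $I(B)=(1,\infty)$ and $\omega_\infty(B_r)\le\pi/2$ for $1<r<\infty$.
\end{lem}
\begin{proof}
We use the standard lift to the unit sphere bundle $\hat\M$ of $V$, equipped with the product of $\mu$ and the normalized measure on the spheres. In a chart and a unitary frame, $\nabla_i=\partial_i+\Gamma_i$ with $\Gamma_i$ skew-Hermitian. The horizontal vector fields are $X_i=\partial_i-(\Gamma_ie)\cdot\partial_e$. Consider
$$\hat{\mathfrak b}(F,G)=\int_{\hat\M}\big(g^{ij}X_iF\,\overline{X_jG}+\kappa^2F\overline G\big)$$
on the closure of the $L_2$-functions of finite energy that are supported over a member of $\mathscr F$. By the chain rule this is a symmetric Dirichlet form. Its operator $\hat B$ is thus a diffusion operator.

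Put $Uu(x,e)=(u(x)|e)$. Then $\|Uu\|_r$ is a fixed multiple of $\|u\|_r$, and $X_iU=U\nabla_i$. Both $X_i$ and $\nabla_i$ are formally skew-adjoint with respect to Lebesgue measure in the chart, so $\nabla_iU^*=U^*X_i$ as well. Therefore $U$ and $U^*$ map the form domains into each other, and $\hat{\mathfrak b}(Uu,F)=\langle Du,DU^*F\rangle$. It follows that $Ue^{-tB}=e^{-t\hat B}U$. So $B_r$ is the part of $\hat B_r$ in a closed invariant subspace, and Proposition~\ref{known2}(b) applies.
\end{proof}

\begin{prop}\label{LP}
We have $\|(\psi(2^kA)f)_k\|_{L_p(\ell_2)}\le C\|f\|_p$ for all $f\in L_p$.
\end{prop}
\begin{proof}
For diffusion operators this follows from Propositions~\ref{known2}(b) and \ref{known}(a). An elliptic system $A$ will be compared, by the method of \cite{KKW06}, with the operator $B$ of Lemma~\ref{bochner} on the same form domain.

Since $\psi(2^kA)=J_k(1-J_k)$, \eqref{energy} gives
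$$\|\psi(2^kA)u\|_2\le C2^{k/2}\|Du\|_2,\qquad\|D\psi(2^kA)f\|_2\le C2^{-k/2}\|f\|_2 .$$
The same bounds hold for $A^*$ and $B$. So $T_{k,l}=\psi(2^kA)\psi(2^{k+l}B)$ satisfies $\|T_{k,l}\|_2\le C2^{-|l|/2}$, where for $l<0$ one passes to the adjoint. By Proposition~\ref{resolvent} with $z=-1$, the numbers $\cR_r((T_{k,l})_k)$ are bounded in $l$ for each $r\in I(A)$. As $I(A)$ is open, interpolation yields
$$\cR_p\big((T_{k,l})_k\big)\le C2^{-\varepsilon|l|}$$
for some $\varepsilon>0$. The kernel of $B$ is $\{u\in W_0:Du=0\}$, and $\psi(2^kA)$ vanishes on it. So \eqref{partition} and the spectral theorem give, for $f\in L_2\cap L_p$,
$$\psi(2^kA)f=\sum_{l\in\Z}T_{k,l}\,(\psi\tilde\psi)(2^{k+l}B)f .$$
Take norms in $L_p(\ell_2)$ and apply Proposition~\ref{known}(a) to $B_p$.
\end{proof}

Applying Proposition~\ref{LP} to $A$ on $L_p$ and to $A^*$ on $L_{p'}$, we obtain
\begin{equation}\label{sandwich}
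\sum_k\big|\langle\psi(2^kA)T_k\psi(2^kA)f,h\rangle\big|\le C\,\cR_p(T_k)\,\|f\|_p\|h\|_{p'}
\end{equation}
for every sequence $(T_k)$ of operators on $L_p$.

\subsection{\bf The angle of the calculus}

\begin{theorem}\label{main}
Let $A$ be a diffusion operator and $1<p<\infty$, or let $A$ be an elliptic system and $p\in I(A)$. Then $A_p$ has a bounded $H^\infty$-calculus, and
$$\omega(A_p)\le\omega_\infty(A_p)\le\max\{\omega(A_p),\omega(A_2)\}.$$
If $A$ is self-adjoint, then $\omega_\infty(A_p)=\omega(A_p)$.
\end{theorem}
\begin{proof}
Let $\max\{\omega(A_p),\omega(A_2)\}<\theta<\theta'<\pi$ and $\varphi\in H_0^\infty(\Sigma_{\theta'})$. By \eqref{partition} and dominated convergence in the Dunford integral,
$$\varphi(A_p)=\sum_k\psi(2^kA_p)T_k\psi(2^kA_p),$$
where
$$T_k=\varphi(A_p)\tilde\psi(2^kA_p)=\frac1{2\pi i}\int_{\partial\Sigma_\theta}\varphi(2^{-k}z)\tilde\psi(z)\,z(z-2^kA_p)^{-1}\,\frac{dz}z .$$
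The function $\tilde\psi(z)/z$ is integrable on the contour. So Proposition~\ref{resolvent} and Minkowski's inequality give $\cR_p(T_k)\le C\|\varphi\|_\infty$. By \eqref{sandwich}, $\|\varphi(A_p)\|_p\le C\|\varphi\|_\infty$. The last assertion holds because $\omega(A_2)=0$ for self-adjoint $A$.
\end{proof}

\begin{cor}\label{MR}
Let $A$ be an elliptic system. Suppose that $\|e^{-tA}\|_r\le Ce^{\omega t}$ for all $t>0$, where $\omega\ge0$ and $r\in[1,\infty]$. If $p=2$, or if $p$ lies strictly between $2$ and $r$, then $\omega_\infty(A_p+\omega)<\pi/2$, and $A_p+\omega$ has maximal regularity. Here $-A_p$ denotes the generator on $L_p$.
\end{cor}
\begin{proof}
Replacing $A$ by $A+\omega$, we may assume $\omega=0$. The semigroup is bounded on $L_r$ and bounded analytic on $L_2$. Hence $p\in I(A)$, and $\omega(A_p)<\pi/2$ by Stein's interpolation theorem \cite{Ste70}. Now apply Theorem~\ref{main} and Proposition~\ref{known}(c).
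\end{proof}

\begin{remark}
For symmetric contraction semigroups, $\omega(A_p)\le\arcsin|1-2/p|$ by \cite{Kri11,LisPer95}. So Theorem~\ref{main} gives a proof of \eqref{1.2} without Bellman functions. Corollary~\ref{MR} applies, for instance, to Neumann and mixed problems for uniformly elliptic complex systems on any open subset of $\R^m$. It requires neither the Sobolev embeddings behind off-diagonal estimates nor the $p$-ellipticity assumed in \cite{CarDra20}.
\end{remark}

\subsection{\bf Spectral multipliers}
Fix $\phi\in C_c^\infty((1/2,2))$ with $\sum_k\phi(2^k\lambda)=1$ for $\lambda>0$. Let $H^\alpha_r$ be the Bessel potential space on $\R$. Functions on $(0,\infty)$ are given the value $0$ at the origin.

\begin{theorem}\label{hormander}
Let $A$ be a self-adjoint diffusion operator or a self-adjoint elliptic system, and let $p\in I(A)$. Suppose that, for some $2\le r\le\infty$ and $\alpha>1/r$,
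\begin{equation}\label{single}
\sup_{t>0}\|F(tA)\|_p\le C\|F\|_{H^\alpha_r},\qquad F\in C_c^\infty((1/4,4)).
\end{equation}
Then, for every $\beta>\alpha$ and every continuous function $m$ on $(0,\infty)$,
\begin{equation}\label{horm}
\|m(A)\|_p\le C_\beta\sup_{t>0}\|\phi\,m(t\,\cdot)\|_{H^\beta_r}.
\end{equation}
\end{theorem}
\begin{proof}
By the spectral theorem and duality we may assume $p>2$. We may also assume that $\beta<\alpha+1$ and that the supremum in \eqref{horm} is $1$. Fix an integer $n>\alpha$.

(i) For $\sigma\in\R$ put
$$E(\lambda)=e^{i\sigma x}-1-(e^{i\sigma}-1)x,\qquad x=(1+\lambda)^{-1}.$$
The right side vanishes at $x=0$ and $x=1$, and $\lambda\partial_\lambda=-x(1-x)\partial_x$. Hence
$$\|\phi\,E(2^j\cdot)\|_{C^n}\le C(1+|\sigma|)^n2^{-|j|},\qquad j\in\Z.$$
Summing \eqref{single} over $j$, we find $\|e^{i\sigma J_k}\|_p\le C(1+|\sigma|)^n$ uniformly in $k$.

(ii) Let $G\in C_c^\infty((1/4,4))$, and write $G(\lambda)=H((1+\lambda)^{-1})$. With a suitable normalization of the Fourier transform,
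$$G(2^kA)=\int_\R\hat H(\xi)e^{i\xi J_k}\,d\xi,\qquad
[\chi,e^{i\xi J_k}]=i\int_0^\xi e^{i(\xi-\sigma)J_k}[\chi,J_k]e^{i\sigma J_k}\,d\sigma .$$
In the last integrand the left factor is unitary on $L_2$, and the right one is controlled by (i). Therefore
\begin{equation}\label{commG}
\|[\chi,G(2^kA)]\|\le C\|G\|_{C^{n+3}}\|[\chi,J_k]\| .
\end{equation}

(iii) The functions $G_k(\lambda)=(1+\lambda)\psi(\lambda)^{-2}\phi(\lambda)m(2^{-k}\lambda)$ are bounded in $H^\beta_r$. Choose $\zeta\in C_c^\infty((-1/8,1/8))$ with integral $1$. Put $\zeta_l=2^l\zeta(2^l\cdot)$ for $l\ge0$, $\zeta_{-1}=0$, and $G_{k,l}=G_k*(\zeta_l-\zeta_{l-1})$. The usual estimates for mollifiers give
$$\|G_{k,l}\|_\infty+\|G_{k,l}\|_{H^\alpha_r}\le C2^{-l(\beta-\alpha)},\qquad\|G_{k,l}\|_{C^{n+3}}\le C2^{l(n+3)}.$$
By \eqref{single} and \eqref{commG}, the sequence $(G_{k,l}(2^kA))_k$ is of type $(C2^{-l(\beta-\alpha)},C2^{l(n+3)})$. Strongly in $L_2$,
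$$m(A)=\sum_{l\ge0}\sum_{k\in\Z}\psi(2^kA)\,J_kG_{k,l}(2^kA)\,\psi(2^kA).$$
By Theorem~\ref{square} and \eqref{sandwich}, the inner sum has norm at most $C(1+l)2^{-l(\beta-\alpha)}$ on $L_p$. Summation over $l$ finishes the proof.
\end{proof}

\begin{cor}\label{complextime}
Let $A$ be self-adjoint, in either class, and let $p\in I(A)$. Suppose that, for some $s\ge0$,
$$\|e^{-zA}\|_p\le C(|z|/\Rp z)^s,\qquad\Rp z>0.$$
Then \eqref{horm} holds with $r=2$ for every $\beta>s+1/2$.
\end{cor}
\begin{proof}
With $G(\lambda)=e^\lambda F(\lambda)$ we have $F(tA)=\int\hat G(\xi)e^{-t(1-i\xi)A}\,d\xi$. By the Cauchy--Schwarz inequality, \eqref{single} holds with $r=2$ for every $\alpha>s+1/2$.
\end{proof}

\subsection{\bf Operators with two different angles}
Let $(\Omega,\mathbb P)$ be a countable probability space with at least two points of positive mass. Let $Y_r$ be the space of functions of mean zero in $L_r(\Omega)$. The product $X=\Omega^{\N}$ is isomorphic to $(0,1)$ as a measure space. Denote by $\E_n$ the conditional expectation given the first $n$ coordinates, and put $\Delta_n=\E_n-\E_{n-1}$. If $T$ acts on functions on $\Omega$, then $T^{(n)}$ denotes its action in the $n$-th coordinate.

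\begin{lem}\label{product}
Let $2<p<\infty$. Suppose that $T$ is bounded on $Y_2$ and on $Y_p$, and that neither spectrum meets $(-\infty,0]$. Let $\theta_r$ be the maximum of $|\arg z|$ on the spectrum of $T$ in $Y_r$. Define
\begin{equation}\label{Aprod}
A=\E_0+\sum_{n\ge1}2^nT^{(n)}\Delta_n
\end{equation}
on the functions of finitely many coordinates. Then its closure $A_p$ in $L_p(X)$ is sectorial, and
$$\omega(A_p)=\theta_p,\qquad\omega_\infty(A_p)=\max\{\theta_p,\theta_2\}.$$
\end{lem}
\begin{proof}
(i) For $|\arg z|\ge\theta>\theta_p$ we have, on $Y_p$,
$$\|z(z-T)^{-1}\|\le C\min\{1,|z|\},\qquad\|z(z-T)^{-1}-1\|\le C\min\{1,|z|^{-1}\}.$$
By Fubini's theorem, the series $\sum_nz(z-2^nT^{(n)})^{-1}\Delta_n$ therefore differs from $\sum_{2^n\le|z|}\Delta_n$ by an absolutely convergent series whose sum is bounded uniformly in $z$. The sum $\sum_{2^n\le|z|}\Delta_n$ telescopes and has norm at most $2$. So $A_p$ is sectorial with $\omega(A_p)\le\theta_p$. Restriction to the range of $\Delta_1$ gives equality.

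(ii) Let $\theta>\max\{\theta_p,\theta_2\}$ and $\varphi\in H_0^\infty(\Sigma_\theta)$. Integration over the boundary of a truncated sector shows that $\varphi(2^nT)$ has norm at most $C\|\varphi\|_\infty$ on $Y_2$ and on $Y_p$. For martingale differences $d_n$, the Burkholder--Rosenthal inequality \cite{Bur73} states that
$$\Big\|\sum_nd_n\Big\|_p\simeq\Big\|\Big(\sum_n\E_{n-1}|d_n|^2\Big)^{1/2}\Big\|_p+\Big(\sum_n\|d_n\|_p^p\Big)^{1/p}.$$
Replacing $d_n$ by $\varphi(2^nT)^{(n)}d_n$ increases each term on the right by a factor of at most $C\|\varphi\|_\infty$. Hence $\omega_\infty(A_p)\le\max\{\theta_p,\theta_2\}$.

(iii) Suppose that $\omega_\infty(A_p)<\theta_2$. Choose $z$ in the spectrum of $T$ in $Y_2$ with $|\arg z|=\theta_2$. As a boundary point of the spectrum, $z$ is an approximate eigenvalue. Let $u\in Y_p$ and $f=(z-T)u$. The operator $(z-2^{-n}A_p)^{-1}$ maps $f(x_n)$ to $u(x_n)$. By Proposition~\ref{known}(b),
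$$\Big\|\frac1N\sum_{n=1}^N|u(x_n)|^2\Big\|_{p/2}\le C\Big\|\frac1N\sum_{n=1}^N|f(x_n)|^2\Big\|_{p/2},$$
with $C$ independent of $u$ and $N$. The law of large numbers in $L_{p/2}$ gives $\|u\|_2\le C\|(z-T)u\|_2$. Since $Y_p$ is dense in $Y_2$, this is a contradiction.
\end{proof}

\begin{theorem}\label{counter}
Let $1<p<\infty$ and $p\ne2$.
\begin{itemize}
\item[(a)] There is a diffusion operator $A$ on $(0,1)$ whose semigroup is positive and for which
$$\omega(A_p)<\omega_\infty(A_p)=\omega(A_2)=\arcsin\tfrac14 .$$
\item[(b)] For every $\theta\in(0,\pi)$ there is a sectorial operator $A$ on $L_p(0,1)$ with $\omega(A)=0$ and $\omega_\infty(A)=\theta$.
\end{itemize}
\end{theorem}
\begin{proof}
By taking adjoints, we may assume $p>2$.

(a) Let $\Omega=\{0,1,2,\dots\}$ and $\mathbb P(j)=3\cdot4^{-j-1}$. The Markov operator
$$Qf(j)=\tfrac14f(j+1)+\tfrac34f(0)$$
preserves $\mathbb P$. Modulo constants it is one quarter of the shift, and the shift has norm $4^{1/r}$ on $L_r(\Omega)$. For $|\zeta|<4^{1/r}$ and $\zeta\ne1$, the function $j\mapsto\zeta^j$ minus its mean is an eigenfunction of $Q$ in $Y_r$, with eigenvalue $\zeta/4$. So the spectrum of $T=1-\frac12Q$ in $Y_r$ is the closed disc with center $1$ and radius $2^{2/r-3}$, and
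$$\theta_p=\arcsin2^{2/p-3}<\arcsin\tfrac14=\theta_2 .$$
Lemma~\ref{product} gives the angles on $L_p$, and step (i) of its proof gives $\omega(A_2)=\theta_2$. Evaluating on constants and on the range of each $\Delta_n$, we see that the operator \eqref{Aprod} equals
$$1+\sum_{k\ge1}2^{k-1}\big(1-Q^{(k)}\E_k\big).$$
Each $Q^{(k)}\E_k$ is a Markov operator preserving the product measure. So the negatives of the partial sums generate positive semigroups, contractive on $L_1$ and $L_\infty$. On a function of finitely many coordinates these semigroups eventually coincide with $e^{-tA}$, which therefore has the same properties.

(b) Let $\Omega=\{(i,j,\epsilon):1\le j\le i<\infty,\ \epsilon=\pm1\}$, with $\mathbb P(i,j,\epsilon)$ proportional to $2^{-i}i^{-j}$. Put
$$Zf(i,j,\epsilon)=\tfrac12i^{-1/2}\big(f(i,j+1,\epsilon)-f(i,j+1,-\epsilon)\big),\qquad j<i,$$
and $Zf(i,i,\epsilon)=0$. Then $Zf$ has mean zero, and $Z$ is a direct sum over $i$ of nilpotent blocks whose norms on $L_r$ are at most $i^{1/r-1/2}$. So its spectrum in $Y_p$ is $\{0\}$. On $Y_2$ it is a contraction. On the functions that are odd in $\epsilon$, its $i$-th block is unitarily equivalent to the nilpotent Jordan block of size $i$. So its spectrum in $Y_2$ is the closed unit disc. Apply Lemma~\ref{product} to $T=e^{\theta Z}$, for which $\theta_p=0$ and $\theta_2=\theta$.
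\end{proof}

By Proposition~\ref{known}(b), part (a) answers every version of \cite[Problem~1]{Fac15} in the negative. Theorem~\ref{main} shows that the answer is positive for symmetric contraction semigroups.

\section{\bf Applications}

\subsection{\bf The Laplacian}
Let $V=V^\sigma_\tau$ be the complexified bundle of $(\sigma,\tau)$-tensors with the Levi-Civita connection, and let $\mu$ be the Riemannian volume. Let $-\Delta=\nabla^*\nabla$ be the elliptic system with $\ba={\rm id}$ and $\kappa=0$, subject to any of the boundary conditions of Section~2.2.

\begin{theorem}
Let $(\M,g)$ be any Riemannian manifold and $1<p<\infty$.
\begin{itemize}
\item[(a)] $\omega_\infty(-\Delta_p)=\omega(-\Delta_p)$.
\item[(b)] Let $|\theta|<\pi/2$. The equation $u_t-e^{i\theta}\Delta u=f$ has maximal regularity in $L_p(\M,V)$ if and only if $e^{i\theta}\Delta_p$ generates a bounded analytic semigroup.
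\item[(c)] If $\|e^{z\Delta}\|_p\le C(|z|/\Rp z)^s$ for $\Rp z>0$, then $-\Delta$ satisfies \eqref{horm} with $r=2$ for every $\beta>s+1/2$.
\end{itemize}
\end{theorem}
\begin{proof}
By Lemma~\ref{bochner}, $I(-\Delta)=(1,\infty)$. So (a) and (c) follow from Theorem~\ref{main} and Corollary~\ref{complextime}. Since $\Delta$ commutes with complex conjugation, the generation property in (b) means $|\theta|+\omega(-\Delta_p)<\pi/2$. By (a), it implies $\omega_\infty(-e^{i\theta}\Delta_p)<\pi/2$, and hence maximal regularity. The converse holds for every operator.
\end{proof}

\subsection{\bf Singular elliptic operators on tensor fields}
Let $\rho\in C^\infty(\M,(0,\infty))$ have bounded gradient, as every singularity function in the sense of \cite{Ama13} does. Let $V=V^\sigma_\tau$ and $\lambda\in\R$. Suppose that the coefficients in \eqref{1.1} are measurable, that $\vec a$ is real and symmetric, and that for some $c_0>0$
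$$c_0\rho^{2-\lambda}\le\vec a\le C\rho^{2-\lambda},\qquad|a_1|_g\le C\rho^{1-\lambda},\qquad|a_0|\le C\rho^{-\lambda}.$$
This includes the $(\rho,\lambda)$-regular, $(\rho,\lambda)$-singular elliptic operators of \cite{Sha16}. Given $\vartheta\in\R$ and $1<p<\infty$, put
$$\beta=p(\vartheta+\tau-\sigma),\qquad d\mu=\rho^\beta\,dV_g,\qquad b=a_1+\beta\,\vec a\cdot\gd\log\rho .$$
Then $L_p$ is the weighted space $L_p^\vartheta(\M,V)$ of \cite{Sha16}. Let $A$ be the operator of the form
$$\fa(u,v)=\int_\M\big[(\vec a\cdot\gd u|\gd v)_g+(\nabla_bu+a_0u|v)_g\big]\,d\mu$$
with the Dirichlet condition. It acts as $\cA$, and we call $A_p$ the realization of $\cA$ in $L_p^\vartheta(\M,V)$. The next result supplies an explicit bound on the potential for tensor fields and $p\ne2$, which was left open in \cite[Remark~3.9]{Sha16}.

\begin{theorem}
Suppose that
\begin{equation}\label{explicit}
\operatorname*{ess\,inf}_{\M}\Big(\Rp(\rho^\lambda a_0)-\frac{\rho^{2\lambda-2}|b|_g^2}{4c_0\min\{1,p-1\}}\Big)>0 .
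\end{equation}
Then the realization of $-\cA$ in $L_p^\vartheta(\M,V)$ generates a contractive analytic semigroup. The realization of $\cA$ has a bounded $H^\infty$-calculus of angle less than $\pi/2$, and maximal regularity.
\end{theorem}
\begin{proof}
Keep the metric and connection on $V$, equip the base with the metric $\rho^{\lambda-2}g$, and take $\kappa=\rho^{-\lambda/2}$. The two components of $Du$ then have the lengths
$$\xi_1=\rho^{1-\lambda/2}|\nabla u|_g,\qquad\xi_2=\rho^{-\lambda/2}|u|_g,$$
and $\fa$ is given by a bounded field $\ba$. Let $\varphi$ be as in \eqref{phi}. In $\Rp\fa(u,\varphi^2u)$, the term containing the derivative of $\varphi$ is the integral of
$$(r-2)\varphi^2(\vec a\cdot\gd|u|\,|\gd|u|)_g$$
over $\{n_1<|u|<n_2\}$. Kato's inequality, in the metric defined by $\vec a$, therefore gives
$$\Rp\fa(u,\varphi^2u)\ge\int_\M\varphi^2\big[c_0\min\{1,r-1\}\xi_1^2-\rho^{\lambda-1}|b|_g\,\xi_1\xi_2+\Rp(\rho^\lambda a_0)\xi_2^2\big]\,d\mu .$$
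By \eqref{explicit}, there is $\varepsilon>0$ such that the quadratic form in brackets is uniformly positive definite for all $r>\min\{2,p\}-\varepsilon$. The case $r=2$ shows that $A$ is an elliptic system. By Lemma~\ref{test} with $c=0$, the operators $(1+tA)^{-1}$, and hence $e^{-tA}$, are contractive on $L_r$ for all these $r$. Corollary~\ref{MR} completes the proof.
\end{proof}

\end{document}
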